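# Information is additive across a Haar rotation: replica formulas for structured PCA and deep orthogonally invariant networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A signal is rotated by a Haar orthogonal matrix and sent through a noisy channel. We prove that the limiting mutual information is an explicit function of two Gaussian-noise curves, one for the signal and one for the channel. Neither needs a product structure, and there is no high-temperature assumption. We deduce the replica formula for spiked matrices with noise from a general trace ensemble, and we determine the mutual information of networks of any depth with orthogonally invariant weights. The replica formula for rotationally invariant linear regression also follows, at every signal-to-noise ratio.

## 1. The problems and previous results

**Structured PCA.** One observes $Y=\frac\theta nXX^\top+Z$, where the symmetric matrix $Z$ has density proportional to $\exp(-\frac n2\operatorname{Tr}V(Z))$. For quadratic $V$, the mutual information was determined in [2, 3]. For other potentials, Barbier, Camilli, Mondelli, Sáenz and Xu [4, 5] predicted it by the replica method. Dudeja, Liu and Ma [6] gave an algorithm with the predicted fixed points and proved it optimal within a class of iterative methods. To our knowledge the information formula has remained open. Its recent rectangular version [7] is also a replica prediction.

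**Generalized linear models and deep networks.** For orthogonally invariant weights, formulas were proposed by Kabashima [8] for one layer, and by Reeves [9] and Gabrié et al. [10] for any depth. Reeves based his formula on a conjectured additivity rule. Proofs exist for Gaussian weights with one layer [11], two layers [10] and any depth [12]. For one layer, proofs also exist when the prior is Gaussian or the matrix has a Gaussian factor [13].

**Linear regression.** The formula for right-orthogonally invariant designs was predicted in [14]. It was proved for designs with a Gaussian factor [15], and by Li, Fan, Sen and Wu [16] when the spectrum of $A^\top A$ is sufficiently narrow.

Two unplanted models with Haar disorder, the Ising spin glass and the spherical perceptron, were recently solved at all temperatures [17]. Those results concern Ising or spherical spins and do not cover the general signals and channels considered here.

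We determine the mutual information in all three problems. We start from the idea behind vector AMP, due to Rangan, Schniter and Fletcher [1] (see also [18]). One splits the unknown into two copies, gives one to the prior and one to the channel, and uses Haar invariance to decouple their *extrinsic precisions*, meaning posterior precision minus input precision. In [1] this is used to track an algorithm for linear regression. We apply it to the exact posterior, after relaxing the equality of the two copies to a Gaussian coupling.

## 2. Results

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. For random variables, $\to$ means convergence in $L^1$ as $n\to\infty$. Unless stated otherwise, $G,N,N'$ are independent standard Gaussian arrays. Side information takes values in standard Borel spaces.

Let $Z$ have a positive density $p_Z$ and be independent of $(W,T)$. The normalized information density is
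$$\iota_Z(W\mid T)=\frac1n\log\frac{p_Z(Z)}{p_{W+Z\mid T}(W+Z\mid T)} .$$
Its mean is $I(W;W+Z\mid T)/n$. We omit the subscript when $Z$ is standard Gaussian.

A **source with profile $\mathcal I$** is a sequence of pairs $(X,S)$, with $X\in\mathbb R^n$ and side information $S$, such that
$$|X|^2/n\to1,\qquad \iota(\sqrt a\,X\mid S)\to\mathcal I(a)\quad(a\ge0).$$
Here $\mathcal I$ is deterministic. An i.i.d. vector with second moment one is a source. Its profile is the scalar mutual information, and $2\mathcal I'(a)=\operatorname{mmse}(a)$.

A **channel with profile $\mathcal J$** is a sequence of maps $v\mapsto g(v)+Z$ on $\mathbb R^n$ satisfying the two conditions below. The map $g$ may be random and unobserved, and is independent of $Z$.

* **(C1)** For every $b\ge0$, $\ \iota_Z(g(G)\mid\sqrt b\,G+N)\to\mathcal J(b)$, a finite constant.
* **(C2)** Suppose $(G',G,T)$ is independent of $(g,Z)$, $G$ is standard Gaussian, and $\mathbb E|G'-G|^2=o(n)$. Then $\iota_Z(g(G')\mid T)-\iota_Z(g(G)\mid T)\to0$.

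**Theorem 1 (additivity).** *Take independent source and channel with profiles $\mathcal I$ and $\mathcal J$, and an independent Haar orthogonal matrix $O$. Then*
$$\iota_Z(g(OX)\mid S,O)\to\mathcal I\boxplus\mathcal J:=\inf_{a\ge0}\sup_{b\ge0}\Big[\mathcal I(a)+\mathcal J(b)-\tfrac12\log\frac{1+a+b}{1+b}\Big].$$

This is Reeves's additivity rule for a Haar matrix, as we check in Section 6.

For a compactly supported law $\nu$ on $[0,\infty)$, put
$$\mathcal P_\nu(a,b)=\mathcal I(a)+\frac12\int\log\frac{s+b}{1+a+b}\,\nu(ds).$$

**Theorem 2 (structured PCA).** *Let $V\in C^2(\mathbb R)$, with $V'$ of polynomial growth and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Let $Z$ be real symmetric with density proportional to $\exp(-\frac n2\operatorname{Tr}V(Z))$, and let $\rho$ be its limiting spectral law. Let $(X,S)$ be an independent source with $|X|^2/n$ bounded in every $L^p$, $p<\infty$. For $\theta>0$ put $Y=\frac\theta nXX^\top+Z$ and*
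$$\varphi(\lambda)=1-\theta V'(\lambda)+\theta^2\int\frac{V'(\lambda)-V'(y)}{\lambda-y}\,\rho(dy).$$
*Then the law $\nu$ of $\varphi$ under $\rho$ is supported in $[0,\infty)$, and*
$$\tfrac1nI(X;Y\mid S)\to\inf_{a\ge0}\sup_{b\ge0}\mathcal P_\nu(a,b).\tag{1}$$

The potential need not be convex, and the support of $\rho$ need not be connected.

For networks, let $X_0$ be a source with profile $\mathcal I_0$ and no side information. Set
$$X_\ell=f_\ell(A_\ell X_{\ell-1},\zeta_\ell)\in\mathbb R^{n_\ell},\qquad A_\ell=U_\ell D_\ell O_\ell,\qquad n_\ell/n_{\ell-1}\to\alpha_\ell\in(0,\infty).$$
We assume the following.

* $U_\ell,O_\ell$ are Haar, $\zeta_\ell$ has i.i.d. entries, and all of these and $X_0$ are independent.
* $D_\ell$ is deterministic with bounded norm, and the spectral law of $D_\ell^\top D_\ell$ tends to $\mu_\ell$.
* $f_\ell$ acts coordinatewise, $f_\ell(\cdot,\zeta)$ is continuous almost everywhere, and $|f_\ell(z,\zeta)|\le C|z|+\kappa(\zeta)$ with $\kappa(\zeta)\in L^2$.
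* The scales are normalized so that $\int\lambda\,d\mu_\ell=\alpha_\ell$ and $\mathbb E f_\ell(G,\zeta)^2=1$.

This includes ReLU, sign and absolute value. With scalar $G,N,N',\zeta$, define
$$\mathcal J^{\rm lin}_{\ell,\gamma}(b)=\frac12\int\log\Big(1+\frac{\gamma\lambda}{1+b}\Big)\mu_\ell(d\lambda),$$
$$\mathcal J^{\rm act}_{\ell,\gamma}(b)=I\big(f_\ell(G,\zeta);\sqrt\gamma f_\ell(G,\zeta)+N'\mid\sqrt b\,G+N\big).$$

**Theorem 3 (any depth).** *Define recursively*
$$\widehat{\mathcal I}_\ell(\gamma)=\alpha_\ell^{-1}\big(\mathcal I_{\ell-1}\boxplus\mathcal J^{\rm lin}_{\ell,\gamma}\big),\qquad \mathcal I_\ell(\gamma)=\widehat{\mathcal I}_\ell\boxplus\mathcal J^{\rm act}_{\ell,\gamma}.$$
*For every $\ell$ and every $\gamma\ge0$, $\ n_\ell^{-1}I(X_\ell;\sqrt\gamma X_\ell+N\mid A_1,\dots,A_\ell)\to\mathcal I_\ell(\gamma)$.*

**Theorem 4 (linear regression).** *Let $(X,S)$ be a source and $Y=DOX+N$. Here $O$ is Haar, $D$ is deterministic with bounded norm, and the spectral law of $D^\top D$ tends to $\mu$. Then $\frac1nI(X;Y\mid S,O)$ tends to the right side of (1), with $\nu$ the law of $1+\lambda$ under $\mu$.*

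To describe estimation errors, write
$$\mathcal J^*(a)=\sup_{b\ge0}\Big[\mathcal J(b)-\tfrac12\log\frac{1+a+b}{1+b}\Big],\qquad F(h)=\inf_{a\ge0}[\mathcal I(a+h)+\mathcal J^*(a)].$$
In Theorems 2 and 4 the channel profile is $\mathcal J_\nu(b)=\frac12\int\log\frac{s+b}{1+b}\,\nu(ds)$. Let $\mathcal E_n(h)$ be the MMSE of $X$, divided by $n$, when $\sqrt h\,X+N'$ is observed in addition to the data.

**Corollary 5.**

*(i) In Theorems 1, 2 and 4, $F$ is concave, and $\mathcal E_n(h)\to2F'(h)$ at every $h>0$ where $F$ is differentiable. In Theorem 2, at the same $h$, the MMSE of $XX^\top$ divided by $n^2$ tends to $1-(1-2F'(h))^2$. At $h=0$, these expressions with $F'(0+)$ are asymptotic lower bounds.*

*(ii) In Theorems 2 and 4, let $X$ be i.i.d. and nonconstant, with no side information. Then the limit (1) is the minimum of $\mathcal P_\nu(a,b)$ over the solutions $a,b\ge0$ of*
$$\operatorname{mmse}(a)=\frac1{1+a+b}=\int\frac{\nu(ds)}{s+b}.\tag{2}$$
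*Moreover $2F'(0+)=\operatorname{mmse}(a_*)$, where $a_*$ is the largest minimizing $a$.*

For structured PCA, (2) is the replica system of [5], with $J=1-\varphi$, $\hat m=a$ and $m=1-\operatorname{mmse}(a)$ in their notation. For regression, (ii) is the conjecture recorded in [16]. In that case (2) is also the fixed-point equation of vector AMP, which is therefore Bayes optimal whenever its state evolution applies and converges to $a_*$.

The information formulas require no added side information. The MMSE formulas are proved with arbitrarily weak side information, and at $h=0$ we claim only the lower bound.

## 3. Three lemmas on Gaussian noise

If a variable $Y$ has density $p$ and $q$ is another density, then $\mathbb E(q/p)(Y)\le1$. Hence
$$\mathbb E[\log(p/q)(Y)]_-\le1,\qquad \mathbb E|\log(p/q)(Y)|\le D(p\|q)+2.\tag{3}$$
Let $(W,W',T)$ be independent of $Z$, and let $p,p'$ be the densities of $W+Z$ and $W'+Z$ given $T$. Then
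$$n[\iota_Z(W\mid T)-\iota_Z(W'\mid T)]=\log\frac{p'(W'+Z)}{p(W'+Z)}+\log\frac{p(W'+Z)}{p(W+Z)}.\tag{4}$$
Bayes' rule also gives
$$\iota(W\mid T,W'+Z)-\iota(W\mid T)=\iota_Z(W'\mid T,W+N)-\iota_Z(W'\mid T).\tag{5}$$

**Lemma 6.** *If $W,W'\in\mathbb R^d$ with $d=O(n)$ and $\mathbb E|W-W'|^2=o(n)$, then $\iota(W\mid T)-\iota(W'\mid T)\to0$.*

*Proof.* The function $\log p(y)+|y|^2/2$ is convex, and $\nabla\log p(W+Z)=-\mathbb E[Z\mid W+Z,T]$. With $\delta=W'-W$, the last term of (4) is therefore at least $-\delta\cdot\mathbb E[Z\mid W+Z,T]-|\delta|^2/2$. This is $o(n)$ in $L^1$. By (3), the negative part of (4) has mean $o(n)$. Now exchange $W$ and $W'$. ∎

We use the following standard facts [19]. Let $W$ be a square-integrable $n\times k$ matrix and $R_\Delta=W\Delta^{1/2}+N$, with $\Delta\succ0$. Put $e=W-\mathbb E[W\mid T,R_\Delta]$, and let $\Gamma$ be the $nk\times nk$ posterior covariance.

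* $\frac2nI(W;R_\Delta\mid T)$ is concave in $\Delta$. Its gradient $C_n(\Delta)=\frac1n\mathbb E[e^\top e]$ is decreasing in the semidefinite order.
* For $k=1$, $C_n'=-\frac1n\mathbb E\operatorname{Tr}\Gamma^2$.
* Independent observations with parameters $\Delta,\Delta'$ are equivalent to one with parameter $\Delta+\Delta'$. Their information densities obey the chain rule.

For a source profile $\mathcal I$, define the Lipschitz function
$$\mathcal I^\sharp(b)=\sup_{a\ge0}[\mathcal I(a)-\tfrac12\log(1+a+b)],\qquad b\ge0.$$

**Lemma 7.** *The function $e^{2\mathcal I}$ is concave, and*
$$\mathcal I(a)=\inf_{b\ge0}[\mathcal I^\sharp(b)+\tfrac12\log(1+a+b)].$$
*If $2\mathcal I'(a)=1/(1+a+b)$, with the right derivative at $a=0$, then $a$ attains the supremum defining $\mathcal I^\sharp(b)$.*

*Proof.* For $k=1$, Cauchy–Schwarz gives $C_n'\le-C_n^2$. Thus $\exp(\frac2nI(X;R_a\mid S))$ is concave in $a$; this is Costa's concavity [20]. The limit $e^{2\mathcal I}$ is concave and nondecreasing, equals $1$ at $0$, and is at most $1+a$.

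Its tangent lines therefore have intercept at least $1$ and slope in $[0,1]$. A tangent line of positive slope is a multiple of $a\mapsto1+a+b$ with $b\ge0$. This proves both assertions at its point of contact. If the slope is zero, let $b\to\infty$ in the infimum. ∎

**Lemma 8.** *Let $k$ be fixed and $\mathbb E|W|^2=O(n)$. Suppose $2\iota(W\Delta^{1/2}\mid T)\to\Phi(\Delta)$, a constant, for all $\Delta\succ0$. Then $\Phi$ is concave with decreasing gradient. At every point of differentiability,*
$$e^\top e/n\to\nabla\Phi(\Delta),\qquad \mathbb E\|\Gamma\|=o(n).$$

*Proof.* Convergence of concave functions gives $C_n(\Delta)\to\nabla\Phi(\Delta)$, which proves the first assertion. It also gives
$$\lim_{s\downarrow0}\liminf_n\operatorname{Tr}C_n(\Delta+s\,\mathrm{Id})=\operatorname{Tr}\nabla\Phi(\Delta).$$
An extra observation with parameter $s\,\mathrm{Id}$ reduces the mean squared error along the top eigenvector of $\Gamma$ to at most $1/s$. It does not increase the error in the orthogonal directions. Hence
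$$\mathbb E\|\Gamma\|\le n\operatorname{Tr}[C_n(\Delta)-C_n(\Delta+s\,\mathrm{Id})]+1/s,$$
and so $\mathbb E\|\Gamma\|=o(n)$.

Next take $B\succeq0$ and an extra observation with parameter $sB$. Apply (3) to its conditional density and to the unit-covariance Gaussian density with the same conditional mean. Up to an error tending to zero in $L^1$,
$$2\iota(W(sB)^{1/2}\mid T,R_\Delta)\le\tfrac1n\big(|N'+e(sB)^{1/2}|^2-|N'|^2\big).$$
The left side tends to $\Phi(\Delta+sB)-\Phi(\Delta)$. The right side is $s\operatorname{Tr}(Be^\top e)/n+o(1)$ in $L^1$. Divide by $s$ and let $s\downarrow0$. The negative part of $\operatorname{Tr}B(e^\top e/n-\nabla\Phi(\Delta))$ then tends to zero in $L^1$. Since the mean tends to zero, so does the variable itself. ∎

## 4. A comparison principle

For a symmetric $2\times2$ matrix $K\succ0$, write $\Sigma=K^{-1}$ and $t=-K_{12}$. Let
$$\mathcal D=\{K\succ0:\Sigma_{11}\le1,\ \Sigma_{22}\le1\}.$$
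This set is closed and convex, and $K\succeq\mathrm{Id}/2$ on it. Call a continuous concave function $\Psi$ on $\mathcal D$ **admissible** if its gradient $C(K)$, at interior points of differentiability, satisfies

* **(A1)** $0\preceq C(K)\preceq K^{-1}$ and $C_{12}=t\det C$;
* **(A2)** $K\preceq K'$ implies $C(K')\preceq C(K)$.

For invertible $C$, (A1) says that the extrinsic precision $C^{-1}-K$ is nonnegative and *diagonal*. This is a nonconvex Hamilton–Jacobi equation, in the spirit of [21]. The next proof uses a discrete form of the adaptive paths of [22].

**Proposition 9.** *Let $\Psi,\widetilde\Psi$ be admissible, and let $K^0\in\mathcal D$ have $t\ge0$. Then*
$$|\Psi-\widetilde\Psi|(K^0)\le\max\{|\Psi-\widetilde\Psi|(D):D\text{ diagonal},\ 1\le D_{ii}\le K^0_{ii}\}.$$

*Proof.* **Parametrizing the gradients.** Extend $C$ to every interior $K$ by taking the monotone limit along differentiability points $K_j\succ K$ that decrease to $K$. The extension is a supergradient and satisfies (A1) and (A2). Extend the gradient $\widetilde C$ of $\widetilde\Psi$ in the same way.

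By (A1), these matrices have the form
$$C(t,\alpha,\beta)=\frac1{1-t^2\alpha\beta}\begin{pmatrix}\alpha&t\alpha\beta\\t\alpha\beta&\beta\end{pmatrix},\qquad0\le\alpha\le\frac1{K_{11}},\quad0\le\beta\le\frac1{K_{22}}.$$
Indeed, if $C$ is invertible, take $1/\alpha,1/\beta$ to be the diagonal entries of $C^{-1}$. If $C$ is singular, (A1) makes it diagonal. The parameter $\beta=\min_x(x,1)C(x,1)^\top$ is increasing in $C$. For $u=(1,-t\alpha)^\top$ and $v=(-t\beta,1)^\top$,
$$C(t,\alpha,\beta')u=(\alpha,0)^\top,\qquad C(t,\alpha',\beta)v=(0,\beta)^\top,\tag{6}$$
whatever $\alpha'$ and $\beta'$ are.

By continuity we may assume that $\Sigma^0_{ii}\le1-2\delta$ for some $\delta>0$. We work in the compact set
$$\mathcal K=\{K\in\mathcal D:t\ge0,\ K_{ii}\le K^0_{ii},\ \Sigma_{ii}\le1-\delta\}.$$
Near this set, $1-t^2\alpha\beta\ge\det K/(K_{11}K_{22})$ is bounded away from zero. All $O(\cdot)$ terms below are uniform on $\mathcal K$.

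**One step.** Given $K\in\mathcal K$, take $\alpha$ from $\widetilde C(K)$. For $\beta\in[0,1/K_{22}]$ define
$$L_\beta=\frac{uv^\top+vu^\top}{1-t^2\alpha\beta}=\frac1{1-t^2\alpha\beta}\begin{pmatrix}-2t\beta&1+t^2\alpha\beta\\1+t^2\alpha\beta&-2t\alpha\end{pmatrix}.$$
These matrices have norm at most a constant $c_0$. Let $\varepsilon$ be small and suppose $t>c_0\varepsilon$. Since
$$L_\beta=L_0-\frac{2t\beta}{1-t^2\alpha\beta}\,uu^\top,$$
$L_\beta$ is decreasing in $\beta$. By (A2), the second parameter $\beta'$ of $C(K+\varepsilon L_\beta)$ is nondecreasing in $\beta$.

The map $\beta\mapsto\min(\beta',1/K_{22})$ is a nondecreasing self-map of a compact interval, so it has a fixed point. Choose this $\beta$ and set $K'=K+\varepsilon L_\beta$. Since $\beta'\le1/K'_{22}$, we have $\beta'=\beta+O(\varepsilon)$. By (6),
$$\operatorname{Tr}(\widetilde C(K)L_\beta)=\frac{-2t\alpha\beta}{1-t^2\alpha\beta}=\operatorname{Tr}(C(K')L_\beta)+O(\varepsilon).$$
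Concavity gives
$$\Psi(K)\le\Psi(K')-\varepsilon\operatorname{Tr}(C(K')L_\beta),\qquad\widetilde\Psi(K')\le\widetilde\Psi(K)+\varepsilon\operatorname{Tr}(\widetilde C(K)L_\beta).$$
Therefore
$$(\Psi-\widetilde\Psi)(K)\le(\Psi-\widetilde\Psi)(K')+O(\varepsilon^2).\tag{7}$$

**Iteration.** A step lowers $t$ by at least $\varepsilon$, keeps it positive, and does not increase $K_{11}$ or $K_{22}$. The bounds on $\alpha,\beta$ show that $\Sigma u$ and $\Sigma v$ have nonnegative entries. Since $\Sigma'=\Sigma-\varepsilon\Sigma L_\beta\Sigma+O(\varepsilon^2)$, it follows that $\Sigma'_{ii}\le\Sigma_{ii}+O(\varepsilon^2)$.

Starting from $K^0$, we therefore stay in $\mathcal K$ and reach $t\le c_0\varepsilon$ in $O(1/\varepsilon)$ steps. Sum (7) and let $\varepsilon\to0$. Finally, exchange $\Psi$ and $\widetilde\Psi$. ∎

**Corollary 10.** *Let $\mathcal I_1,\mathcal I_2$ be source profiles. Suppose $\Psi$ is admissible and equals $2\mathcal I_1(K_{11}-1)+2\mathcal I_2(K_{22}-1)$ on diagonal matrices. Then, for $t\ge0$,*
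$$\Psi(K)=\inf_{a_1,a_2\ge0}\big[\log\det(K+\operatorname{diag}(a_1,a_2))+2\mathcal I_1^\sharp(a_1)+2\mathcal I_2^\sharp(a_2)\big].\tag{8}$$

*Proof.* Let $\Psi_j$ be the right side with $a=(a_1,a_2)$ restricted to $[0,j]^2$. It is continuous and concave. At a point of differentiability its gradient is $(K+\operatorname{diag}a)^{-1}$ for every minimizer $a$. The minimizer is therefore unique, and (A1) holds.

Let $K\preceq K'$ be two such points, with minimizers $a,a'$. Put $d=a-a\wedge a'=a\vee a'-a'$. The function $B\mapsto\log\det(B+\operatorname{diag}d)-\log\det B$ is decreasing on positive definite matrices, and $K+\operatorname{diag}(a\wedge a')\preceq K'+\operatorname{diag}a'$. So replacing $(a,a')$ by $(a\wedge a',a\vee a')$ does not increase the sum of the two objectives. Uniqueness forces $a\le a'$, which gives (A2).

By Lemma 7 and Dini's theorem, $\Psi_j\to\Psi$ uniformly on compact sets of diagonal matrices. Apply Proposition 9. ∎

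## 5. The two-copy model

Let $\omega=(X_1,X_2,S)$ have any law with $|X_1|^2=|X_2|^2=n$. Under a reference law $\mathbb Q$, take the following independent variables: $\omega$, radii $r_1,r_2$ with $nr_i^2\sim\chi_n^2$, and Haar matrices $O=(O_1,O_2)$ in $SO(n)$. Put
$$W_i=r_iO_iX_i .$$
Then $W=(W_1,W_2)$ is a standard Gaussian $n\times2$ matrix independent of $\omega$. Given $(\omega,W)$, each $O_i$ is Haar conditioned on the constraint $O_iX_i=W_i/r_i$. It is thus uniform on a coset of $SO(n-1)$, as in [1, Lemma 4].

The parameters of the model are pairs $(K,M)$ with $K\in\mathcal D$, $M\succeq0$ and $M_{ii}+\Sigma_{ii}=1$. Its law $\mathbb P$ keeps the conditional law of all variables given $W$, but takes
$$W=m+\xi .$$
Here $m$ and $\xi$ are independent, with i.i.d. rows of laws $\mathcal N(0,M)$ and $\mathcal N(0,\Sigma)$. One observes $(m,S,O)$, and $\langle\cdot\rangle$ denotes posterior expectation.

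Given $m$, the density of $\mathbb P$ with respect to $\mathbb Q$ is $(\det K)^{n/2}e^H$, where
$$H=\tfrac12|W|^2-\tfrac12\operatorname{Tr}[(W-m)K(W-m)^\top].$$
With $m$ held fixed, define $\psi_n=-\frac2n\log\mathbb E_{\mathbb Q}[e^H\mid S,O]$. Thus
$$\frac2n\log\frac{d\mathbb P_{S,O\mid m}}{d\mathbb Q_{S,O}}=\log\det K-\psi_n.\tag{9}$$

**Lemma 11.** *There are functions $f_n(K,M;\omega)$ such that*
$$\sup_\omega\mathbb E\big[|\psi_n-f_n(K,M;\omega)|\,\big|\,\omega\big]\to0 .$$
*On compact parameter sets they are bounded and equicontinuous, uniformly in $n$ and $\omega$. The same convergence holds if $m$ is deterministic with $m^\top m=nM$.*

*Proof.* If $\mathrm{Id}/2\preceq K\preceq\kappa\,\mathrm{Id}$, then
$$(\tfrac12-\kappa)|W|^2-\kappa|m|^2\le H\le\tfrac38|W|^2+\tfrac14|m|^2 .$$
Under $\mathbb Q$, $|W|^2$ is $\chi^2_{2n}$ and independent of $(S,O)$. Integrating gives $|\psi_n|\le C(1+|m|^2/n)$ and $\langle e^{|W|^2/16}\rangle\le e^{C(n+|m|^2)}$. Hence
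$$\langle|W|^{2p}\rangle\le C_p(n+|m|^2)^p.\tag{10}$$
So the derivatives of $\psi_n$ in $(K,m/\sqrt n,O_1,O_2)$ have Frobenius norm at most $C(1+|m|^2/n)$. The Poincaré constant of $SO(n-1)^2$ is $O(1/n)$ [23, §4.4]. The variance of $\psi_n$ given $(\omega,m,\xi)$ is therefore at most $C(1+|m|^2/n)^2/n$.

Consider the conditional mean on the region $|m|^2\le4n$, $n/2\le|W_i|^2\le2n$. Changing $W_i$ to $W_i'$ changes the law of $O_i$ by a plane rotation through an angle $O(|W_i-W_i'|/\sqrt n)$. So the conditional mean is uniformly Lipschitz in $(K,m/\sqrt n,\xi/\sqrt n)$. It is also invariant under a common rotation of the four columns of $(m,\xi)$.

For $n\ge5$ it is therefore a uniformly continuous function of $K$ and of the normalized $4\times4$ Gram matrix of $(m,\xi)$. Let $f_n$ be its value at the Gram matrix $\operatorname{diag}(M,\Sigma)$. The law of large numbers completes the proof. ∎

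**Proposition 12.** *Suppose that, along a subsequence, $\psi_n\to\Psi(K,M)$ for all parameters, with $\Psi$ deterministic and continuous. Then $\Psi$ does not depend on $M$, and it is admissible.*

*Proof.* **Step 1: independence of $M$.** Fix $K$ and two choices $M,M'$. Choose deterministic $m,m'$, supported on the first two rows, with Gram matrices $nM,nM'$. Since $M$ and $M'$ have the same diagonal, we can take $m'=(\Theta m_1,m_2)$, where $\Theta$ is a fixed rotation of the first two coordinates.

In the model with $m'$, replace $O_1$ by $\Theta^{-1}O_1$. This preserves $\mathbb Q$. It produces the model with $m$, except that $\xi$ is replaced by $(\Theta^{-1}\xi_1,\xi_2)$. The two laws of $\xi$ differ only in four coordinates, where they are fixed nondegenerate Gaussian laws. The two models are thus mutually contiguous.

Let $p,p'$ be their densities for $(S,O)$ with respect to $\mathbb Q$. By (9), Lemma 11 and contiguity, $\frac2n\log(p'/p)$ tends to $\Psi(K,M)-\Psi(K,M')$ in probability under the first model. Under that model $\mathbb E[p'/p]\le1$, so the limit is at most zero. By symmetry it is zero.

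**Step 2: concavity and monotonicity.** Start from the model $(K^0,M^0)$, with mean $m^0$, and also observe $R_\Delta=W\Delta^{1/2}+N$. Given $(m^0,R_\Delta)$, the matrix $W$ is Gaussian with precision $K=K^0+\Delta$. Its conditional mean $m$ has row covariance $M=M^0+\Sigma^0-\Sigma$. So we obtain the model $(K,M)$.

The law of large numbers gives $2\iota(W\Delta^{1/2}\mid m^0)\to\log\det K-\log\det K^0$. Bayes' rule and (9) then give
$$2\iota(W\Delta^{1/2}\mid m^0,S,O)\to\Psi(K^0+\Delta)-\Psi(K^0).$$
Every interior $K$ with diagonal $M$ arises in this way, from $K^0=K-\varepsilon\,\mathrm{Id}$ and $M^0=M+\Sigma-\Sigma^0\succ0$.

Lemma 8 shows that $\Psi$ is locally concave, hence concave, and that (A2) holds. Fix an interior point of differentiability, take $M$ diagonal, and put $e=\xi-\langle\xi\rangle$ and $C=\nabla\Psi(K)$. Lemma 8 gives $e^\top e/n\to C$, so $0\preceq C\preceq\Sigma$. It also gives
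$$\mathbb E|e_i\cdot\langle\xi_j\rangle|\le\mathbb E\big[\|\Gamma\|^{1/2}|\langle\xi_j\rangle|\big]=o(n).$$
All moments of $|\xi|^2/n$ are bounded. Hence
$$e^\top\xi/n\to C\quad\text{in }L^2.\tag{11}$$

**Step 3: the extrinsic precision is diagonal.** For antisymmetric $\Omega$, let $\partial$ be the derivative at $s=0$ along
$$(O_1,m_1)\mapsto(e^{s\Omega}O_1,e^{s\Omega}m_1).$$
Since $M$ is diagonal, this flow preserves $\mathbb Q\otimes\operatorname{Law}(m)$. So $\mathbb E[\partial f+f\,\partial H]=0$ for $f=e_2\cdot\Omega\xi_1$; differentiation under the integral is justified by (10). We have
$$\partial\xi_1=\Omega\xi_1,\qquad\partial\xi_2=0,\qquad\partial H=t\,\xi_2\cdot\Omega\xi_1,\qquad\partial\langle\xi_2\rangle=\langle e_2\,\partial H\rangle .$$
Also $\mathbb E[\langle e_2\partial H\rangle\cdot\Omega\xi_1]=\mathbb E[(e_2\cdot\Omega\langle\xi_1\rangle)\,\partial H]$. The identity becomes
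$$\mathbb E[e_2\cdot\Omega^2\xi_1]+t\,\mathbb E[(e_2\cdot\Omega e_1)(\xi_2\cdot\Omega\xi_1)]=0 .$$
Sum over the elementary matrices $\Omega=E_{ij}-E_{ji}$, $i<j$. They satisfy
$$\sum\Omega^2=-(n-1)\mathrm{Id},\qquad\sum(x\cdot\Omega y)(z\cdot\Omega w)=(x\cdot z)(y\cdot w)-(x\cdot w)(y\cdot z).$$
We obtain the exact identity
$$(n-1)\,\mathbb E[e_2\cdot\xi_1]=t\,\mathbb E\det(e^\top\xi).$$
By (11), $C_{12}=t\det C$. This proves (A1). ∎

The next step removes the assumption that the limit is deterministic.

**Proposition 13.** *Let $(X_1,S_1)$ and $(X_2,S_2)$ be independent sources with $|X_i|^2=n$, and put $S=(S_1,S_2)$. Then, for $t\ge0$, $\psi_n$ converges in $L^1$ to the right side of (8).*

*Proof.* First let $K=\operatorname{diag}(1+\gamma_1,1+\gamma_2)$ and let $M$ be diagonal. We can realize $m_i=\sqrt{\gamma_i}R_i/(1+\gamma_i)$ with $R_i=\sqrt{\gamma_i}W_i+N_i$. Completing the square gives
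$$\psi_n=\sum_{i=1}^2\Big[2\iota(\sqrt{\gamma_i}\,r_iX_i\mid S_i)+\frac{|N_i|^2}n-\frac{|R_i|^2}{n(1+\gamma_i)}\Big],$$
where the noise in $\iota$ is $O_i^\top N_i$. By Lemma 6 this tends to $2\mathcal I_1(\gamma_1)+2\mathcal I_2(\gamma_2)$.

By Lemma 11, the random functions $f_n(\cdot\,;\omega)$ are tight in the topology of locally uniform convergence. Take a subsequential limit law, and any $\Psi$ in its support. This $\Psi$ has the diagonal values just computed. Along the subsequence, choose $\varepsilon_n\to0$ so slowly that the events
$$E_n=\{\omega:\operatorname{dist}(f_n,\Psi)<\varepsilon_n\}$$
eventually have probability at least $1/n$.

Replace the law of $\omega$ by its conditional law given $E_n$. The new model is $\mathbb P(\cdot\mid E_n)$, and its free energy is
$$\psi_n'=\psi_n-\frac2n\log\frac{\mathbb P(E_n\mid m,S,O)}{\mathbb P(E_n\mid S)} .$$
For any $\sigma$-field $\mathcal F$, concavity of $-x\log x$ gives
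$$\mathbb E[-\log\mathbb P(E_n\mid\mathcal F)\mid E_n]\le-\log\mathbb P(E_n)\le\log n .$$
Together with Lemma 11, this shows that $\psi'_n\to\Psi(K,M)$ in the new model.

Proposition 12 allows any law of $\omega$, so $\Psi$ is independent of $M$ and admissible. By Corollary 10 it is given by (8). Hence every subsequential limit law of $f_n(K,M;\omega)$ is the same point mass. Lemma 11 finishes the proof. ∎

## 6. Proof of Theorem 1

A fixed reflection of $X$ does not change its profile. By conditioning on $\det O$, we may therefore take $O$ Haar in $SO(n)$. Write $\bar v=\sqrt n\,v/|v|$, with any convention at zero.

**The two sources.** The first is $(X_1,S_1)=(\bar X,S)$. It has profile $\mathcal I$ by Lemma 6.

For the second, take $X_2$ uniform on the sphere of radius $\sqrt n$ and $S_2=Y:=g(X_2)+Z$. Then $G=r_2X_2$ is standard Gaussian and $X_2=\bar G$. By (5), (C1) and (C2),
$$\iota(\sqrt b\,G\mid Y)\to\mathcal I_2(b):=\tfrac12\log(1+b)+\mathcal J(b)-\mathcal J(0).$$
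By Lemma 6, $(X_2,S_2)$ is a source with profile $\mathcal I_2$. Note that
$$\mathcal J^*=\mathcal J(0)+\mathcal I_2^\sharp.\tag{12}$$

**The coupling.** Take $M=0$ and $\Sigma=\left(\begin{smallmatrix}1&c\\c&1\end{smallmatrix}\right)$ with $0\le c<1$. Put $U=O_2^\top O_1$. The density $d\mathbb P/d\mathbb Q$ is the ratio of the densities of $\mathcal N(cUr_1\bar X,(1-c^2)\mathrm{Id})$ and $\mathcal N(0,\mathrm{Id})$, evaluated at $G$.

So under $\mathbb P$ the variables $(X,S)$, $r_1$, $U$ and $(g,Z)$ remain independent, $U$ is Haar, and
$$G=c\,Ur_1\bar X+\sqrt{1-c^2}\,N'.$$
In particular, $G$ is still standard Gaussian. The density in (9) equals $p(Y\mid S,U)/p(Y)$. Hence
$$\iota_Z(g(\bar G)\mid S,U)=\iota_Z(g(\bar G))+\tfrac12(\psi_n-\log\det K).$$
By Proposition 13, this tends to
$$\Lambda(c)=\mathcal J(0)+\inf_{a_1,a_2\ge0}\Big[\tfrac12\log\big(1+a_1+a_2+(1-c^2)a_1a_2\big)+\mathcal I^\sharp(a_1)+\mathcal I_2^\sharp(a_2)\Big].$$

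**Joining the copies.** Each $\Lambda(c)$ is nonnegative, being a limit of mutual informations. Since infima commute, $\Lambda(c)\downarrow\Lambda(1)$ as $c\uparrow1$. Lemma 7 evaluates the infimum over $a_1$ in $\Lambda(1)$, and (12) then gives
$$\Lambda(1)=\inf_{a\ge0}[\mathcal I(a)+\mathcal J^*(a)]=\mathcal I\boxplus\mathcal J.$$
Choose $c=c_n\uparrow1$ so slowly that $\iota_Z(g(\bar G)\mid S,U)\to\Lambda(1)$. Both $\mathbb E|\bar G-G|^2$ and $\mathbb E|UX-G|^2$ are then $o(n)$. Two applications of (C2) replace $\bar G$ by $UX$. ∎

**Reeves's form.** For $u\in(0,1]$, let $\mathsf L\mathcal I(u)=\sup_{a\ge0}[\mathcal I(a)-au/2]$. For the Gaussian profile this equals $\mathsf L_0(u)=\frac12(u-1-\log u)$. The inequality $\log x\le ux-1-\log u$ gives
$$\mathsf L\mathcal I(u)-\mathsf L_0(u)\le\inf_{b\ge0}[\mathcal I^\sharp(b)+bu/2].$$
Equality holds: if $a$ attains $\mathsf L\mathcal I(u)$, use the supporting line of $e^{2\mathcal I}$ at $a$, for which $b=1/u-1-a$. Substituting this for both profiles yields
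$$\mathcal I\boxplus\mathcal J=\inf_{0<u\le1}\big[\mathsf L\mathcal I(u)+\mathcal J(0)+\mathsf L\mathcal I_2(u)-\mathsf L_0(u)\big].$$
For deterministic $g$, this is the additive potential postulated in [9].

## 7. Proof of Theorem 2

### 7.1 The noise

The spectral law of $Z$ converges weakly in probability to the minimizer $\rho$ of $\int V\,d\rho-\iint\log|x-y|\,d\rho\,d\rho$. This measure is compactly supported and has finite logarithmic energy, hence no atoms [23, §2.6].

Let $\mathsf s(z)=\int(z-y)^{-1}\rho(dy)$ for nonreal $z$. Perturb $\rho$ along the real and imaginary parts of the vector field $y\mapsto(z-y)^{-1}$. Stationarity gives
$$\mathsf s(z)^2=\int\frac{V'(y)}{z-y}\,\rho(dy).\tag{13}$$

Given the other eigenvalues, one eigenvalue has density proportional to $e^{-nV(x)/2}\prod_j|x-\lambda_j|$. Bound each factor by $(1+|x|)(1+|\lambda_j|)$. Jensen's inequality on $[-1,1]$ bounds the normalizing integral below by $e^{-Cn}\prod_j(1+|\lambda_j|)$. The density is thus at most $e^{Cn}(1+|x|)^ne^{-nV(x)/2}$. It follows that $\|Z\|$ is bounded in every $L^p$, and is at most a constant with probability tending to one.

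Let $\sigma_n$ and $\tau_n$ be the spectral measures of $Z$ and $Z+\theta GG^\top/n$ at the vector $G/\sqrt n$. Then $\sigma_n\to\rho$ weakly in probability. By the Sherman–Morrison formula, $\tau_n$ converges in the same sense to the measure $\tau$ with Stieltjes transform $\mathsf s/(1-\theta\mathsf s)$.

We claim that
$$\rho(\varphi<0)=\tau(\varphi<0)=0.\tag{14}$$
Consider the real quadratic polynomial
$$q_\lambda(w)=w^2-V'(\lambda)w+\int\frac{V'(\lambda)-V'(y)}{\lambda-y}\,\rho(dy).$$
By (13), locally uniformly in $\lambda$,
$$|q_\lambda(\mathsf s(\lambda+i\eta))|\le C\int\frac{\eta}{|\lambda-y+i\eta|}\,\rho(dy).$$
The right side tends to zero uniformly as $\eta\downarrow0$, because $\rho$ has no atoms.

Now $\varphi(\lambda)=\theta^2q_\lambda(1/\theta)$. Where this is negative, both roots of $q_\lambda$ are real and differ from $1/\theta$. So the imaginary parts of $\mathsf s$ and $\mathsf s/(1-\theta\mathsf s)$ tend to zero, locally uniformly on the open set $\{\varphi<0\}$. Stieltjes inversion proves (14).

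### 7.2 The channel

Choose a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put
$$g(v)=\theta\,\chi(|v|^2/n)\,vv^\top/n .$$
In nuclear norm, $g$ is bounded by $3\theta$ and is $(C/\sqrt n)$-Lipschitz.

**Condition (C2).** Apply (4) with $W=g(G)$ and $W'=g(G')$. The density $p$ is a mixture of translates of $p_Z$ by matrices of norm at most $3\theta$. So the last term of (4) is at most
$$C\sqrt n\,|G-G'|\max_{|y|\le\|Z\|+6\theta}|V'(y)|$$
in absolute value. This is $o(n)$ in $L^1$. Conclude by (3) and symmetry, as in Lemma 6.

**Condition (C1).** Fix $b>0$, and put $R=\sqrt b\,G+N$ and $Y=g(G)+Z$. The posterior density of $G$ given $(R,Y)$ is
$$\pi(v)\propto\exp\Big(-\tfrac{1+b}2|v|^2+\sqrt b\,R\cdot v-\tfrac n2\operatorname{Tr}V(Y-g(v))\Big).$$
We compare it with the Gaussian density $\pi_0$ of precision $B=\varphi_+(Y)+b\,\mathrm{Id}$ and mean $\sqrt b\,B^{-1}R$. On the event $|G|^2<2n$,
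$$\nabla\log(\pi/\pi_0)(G)=\varphi_+(Y)G-G+\theta V'(Z)G .$$

On this event, the identity $Y^k-Z^k=\sum_{j<k}Y^j(Y-Z)Z^{k-1-j}$ gives, for every polynomial $f$,
$$f(Y)G-f(Z)G=\theta\int\frac{f(Y)-f(y)}{Y-y}\,\sigma_n(dy)\,G .$$
By approximation in $C^1$, this holds for $f=V'$. Hence $G-\theta V'(Z)G=\varphi_n(Y)G$, where $\varphi_n$ is defined like $\varphi$ with $\sigma_n$ in place of $\rho$. Therefore
$$\tfrac1n|\nabla\log(\pi/\pi_0)(G)|^2=\int(\varphi_+-\varphi_n)^2\,d\tau_n .$$
This tends to zero in probability, by (14) and because $\varphi_n\to\varphi$ locally uniformly in probability. On the whole probability space, the left side is bounded by $|G|^2/n$ times a polynomial in $\|Z\|$. So it tends to zero in $L^1$.

The Gaussian logarithmic Sobolev inequality [24] now gives
$$\mathbb E\,D(\pi\|\pi_0)\le\frac1{2b}\,\mathbb E|\nabla\log(\pi/\pi_0)(G)|^2=o(n).$$
By (3), $\frac1n\log(\pi/\pi_0)(G)\to0$. The law of $\widetilde G=B^{1/2}(G-\sqrt b\,B^{-1}R)$ has relative entropy $o(n)$ with respect to the standard Gaussian. Talagrand's transport inequality $W_2^2\le2D$ [24] gives $|\widetilde G|^2/n\to1$.

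By Bayes' rule, $\iota_Z(g(G)\mid R)=\frac1n\log[\pi(G)/p(G\mid R)]$, where $p(\cdot\mid R)$ is Gaussian with precision $1+b$. Consequently
$$\iota_Z(g(G)\mid R)-\frac1{2n}\log\det\frac B{1+b}\to0 .$$
Since $Y-Z$ has rank at most one, the spectral law of $Y$ tends to $\rho$. Using (14), we obtain $\iota_Z(g(G)\mid R)\to\mathcal J_\nu(b)$.

For $b=0$, note that by (3),
$$\mathbb E|\iota_Z(g(G))-\iota_Z(g(G)\mid R)|\le\frac{I(R;Y)+2}n\le\tfrac12\log(1+b)+\frac2n .$$
Let $b\downarrow0$ and use monotone convergence. This shows that $\mathcal J_\nu(0)$ is finite and that (C1) holds at $b=0$.

### 7.3 Conclusion

We have $g(OX)=Og(X)O^\top$, and $Z$ is orthogonally invariant. So $\iota_Z(g(OX)\mid S,O)$ has the same law as $\iota_Z(g(X)\mid S)$. Theorem 1 gives (1) for the truncated model.

To remove $\chi$, let $E=\{|X|^2>2n\}$, so that $\mathbb P(E)\to0$. Revealing $1_E$ changes the mutual information by at most $\log2$. The two models agree off $E$. In either model, the contribution of $E$ is at most
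$$\mathbb E[1_E\,D(P_{Y\mid X}\|P_Z)]=\tfrac n2\,\mathbb E[1_E(\operatorname{Tr}V(Y)-\operatorname{Tr}V(Z))].$$
This is $o(n)$ by the moment bounds and the polynomial growth of $V'$. ∎

## 8. The remaining proofs

**Theorem 4.** We may assume that $D$ is diagonal with at most $n$ rows. For $g(v)=Dv$ with Gaussian noise, (C2) follows from Lemma 6. The information density in (C1) is an average of independent terms with bounded variances. Its mean tends to $\frac12\int\log(1+\frac\lambda{1+b})\,d\mu=\mathcal J_\nu(b)$. Apply Theorem 1. ∎

**Theorem 3.** The same calculation shows that $v\mapsto\sqrt\gamma D_\ell v+N$ is a channel with profile $\mathcal J^{\rm lin}_{\ell,\gamma}$.

For $v\mapsto\sqrt\gamma f_\ell(v,\zeta_\ell)+N$, the law of large numbers gives (C1) with profile $\mathcal J^{\rm act}_{\ell,\gamma}$. Suppose $\mathbb E|G'-G|^2=o(n)$, and choose a uniform index $j$. Almost everywhere continuity gives $f_\ell(G'_j,\zeta_j)-f_\ell(G_j,\zeta_j)\to0$ in probability. The growth bound makes the squares uniformly integrable. Hence
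$$\mathbb E|f_\ell(G',\zeta_\ell)-f_\ell(G,\zeta_\ell)|^2=o(n),\tag{15}$$
and Lemma 6 gives (C2).

Now induct on $\ell$, with the earlier Haar matrices as side information. The vector $\widehat X_\ell=D_\ell O_\ell X_{\ell-1}$ satisfies $|\widehat X_\ell|^2/n_\ell\to1$, by concentration on the sphere. Theorem 1, applied for each $\gamma$, shows that it is a source with profile $\widehat{\mathcal I}_\ell$.

The vector $U_\ell\widehat X_\ell$ is isotropic, so it can be coupled to a standard Gaussian vector with mean squared error $o(n)$. Then (15) gives $|X_\ell|^2/n_\ell\to1$. A second application of Theorem 1 shows that $X_\ell$ is a source with profile $\mathcal I_\ell$. Its conditional law depends on the Haar matrices only through $A_1,\dots,A_\ell$. ∎

**Corollary 5(i).** The source $(X,(S,\sqrt hX+N'))$ has profile $\mathcal I(h+\cdot)-\mathcal I(h)$. Let $Y=g(OX)+Z$. By (5) and Theorem 1,
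$$\iota(\sqrt h\,X\mid S,O,Y)\to F(h)-F(0).$$
Lemma 8 gives concavity of $F$ and the limit of $\mathcal E_n(h)$.

If $\widehat X$ is the posterior mean, Lemma 8 also gives $|\widehat X|^2/n\to1-2F'(h)$. The posterior mean of $XX^\top$ is $\widehat X\widehat X^\top+\Gamma$, and $|\Gamma|^2\le\|\Gamma\|\operatorname{Tr}\Gamma$. Under the moment assumption of Theorem 2, $\mathbb E|\Gamma|^2=o(n^2)$, which gives the matrix MMSE. The cutoff $\chi$ changes the data only on an event of vanishing probability, so by the same moment assumption it does not affect these limits.

Finally, side information cannot increase an MMSE. Letting $h\downarrow0$ gives the lower bounds. ∎

**Corollary 5(ii).** Here $\mathcal I$ is $C^1$ and strictly increasing. The function $\mathcal J^*$ is continuous and vanishes for large $a$. So $\mathcal I+\mathcal J^*$ has a largest minimizer $a_*$. The envelope theorem gives $2F'(0+)=\operatorname{mmse}(a_*)$.

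Let $\mathcal I_2$ be as in (12), so that $2\mathcal I_2'(b)=\int(s+b)^{-1}\nu(ds)$. If $(a,b)$ solves (2), then by Lemma 7 the point $b$ attains the supremum in $\mathcal I_2^\sharp(a)$. Thus $\mathcal P_\nu(a,b)=\mathcal I(a)+\mathcal J^*(a)$. It remains to show that $a_*$ belongs to a solution.

Since $0<\operatorname{mmse}(a)\le1/(1+a)$, we can define $b\ge0$ by $\operatorname{mmse}(a_*)=1/(1+a_*+b)$. By Lemma 7,
$$\mathcal I(a)\le\mathcal I^\sharp(b)+\tfrac12\log(1+a+b),\quad\text{with equality at }a_*.\tag{16}$$
So $a_*$ also minimizes $\frac12\log(1+a+b)+\mathcal I_2^\sharp(a)$. By Lemma 7 this minimum is $\mathcal I_2(b)$. Hence $b$ attains the supremum in $\mathcal I_2^\sharp(a_*)$.

If $b>0$, stationarity gives (2). If $b=0$, it gives $\int s^{-1}\nu(ds)=1/(1+a_0)$ for some $a_0\ge a_*$. Then $0$ also attains the supremum in $\mathcal I_2^\sharp(a_0)$, and (16) shows that $a_0$ minimizes $\mathcal I+\mathcal J^*$. Therefore $a_0=a_*$, and (2) holds again. ∎
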